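\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Opt}{\mathrm{OPT}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Extend}{\textnormal{\textsc{Extend}}}
\newcommand{\Shrink}{\textnormal{\textsc{Shrink}}}
\newcommand{\Repair}{\textnormal{\textsc{Repair}}}
\newcommand{\Robustify}{\textnormal{\textsc{Robustify}}}
\newcommand{\Rebuild}{\textnormal{\textsc{Rebuild}}}

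\title{Fully Dynamic $k$-Clustering\\ with Constant Worst-Case Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dynamic $(k,p)$-clustering, weighted points of a metric space arrive and depart, and we must keep at most $k$ centers that approximately minimize the $\ell^p$-norm of the distances from the points to the centers. The cases $p=1,2,\infty$ correspond to $k$-median, $k$-means and $k$-center.

[Bhattacharya, Costa, Garg, Lattanzi and Parotsidis, FOCS'24] obtained an $O(p/\epsilon)$ approximation with amortized recourse $\tilde O(k^\epsilon/\epsilon)$ and amortized update time $\tilde O(k^{1+\epsilon}p/\epsilon^3)$. For $k$-median and $k$-means, later work reached an $O(1)$ approximation in $\tilde O(k)$ update time. The recourse, however, still grows with the aspect ratio $\Delta$: the best bounds are $O(\log^2\Delta)$ amortized [Bhattacharya, Costa and Farokhnejad, STOC'25] and $O(\log^3\Delta)$ in the worst case [Fan, 2026]. We show that constant recourse suffices.

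\medskip\noindent
(I) For every $p\in[1,\infty]$, we maintain an $O(1)$ approximation with $O(1)$ \emph{worst-case} recourse and $\tilde O(k)$ \emph{worst-case} update time, against an adaptive adversary. None of the three bounds depends on $p$.

\medskip\noindent
(II) The same approximation ratio and recourse can be achieved deterministically in $\tilde O(n)$ worst-case update time. If running time is ignored, they can be achieved for every monotone symmetric norm.
\end{abstract}

\section{Introduction}

Let $V$ be a set of at most $n$ points in a metric space with distance function $d$, and let each $y\in V$ have a weight $w(y)>0$. The \emph{$(k,p)$-clustering} problem asks for a set $S\subseteq V$ of at most $k$ centers that minimizes
\[
\cl(S):=\Big(\sum_{y\in V}w(y)\,d(y,S)^p\Big)^{1/p},
\]
where $d(y,S):=\min_{x\in S}d(y,x)$. For $p=\infty$ the objective is $\max_{y\in V}d(y,S)$. Thus $p=1$ is $k$-median, $p=2$ is the square root of $k$-means, and $p=\infty$ is $k$-center.

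\medskip\noindent{\bf The Dynamic Setting.}
The set $V$ starts empty, and each \emph{update} inserts or deletes one weighted point. After every update the algorithm must hold a solution $S\subseteq V$. Its \emph{recourse} is the number of points that enter or leave $S$ during an update, and its \emph{update time} is the time it spends on an update. We write $\Delta$ for the aspect ratio, and $\tilde O(\cdot)$ hides factors polylogarithmic in $n$ and $\Delta$.

There are two basic limits. Recourse $\Omega(1)$ is unavoidable, since on an input of $k$ points every point must be a center. Update time $\Omega(k)$ is unavoidable for a constant approximation, because static $k$-median needs $\Omega(nk)$ time~\cite{MP04}. We ask whether both limits can be met together.

\begin{center}
\fbox{\parbox{0.92\linewidth}{{\bf Question.} Can we maintain an $O(1)$ approximation for $(k,p)$-clustering with $O(1)$ recourse and $\tilde O(k)$ update time? Can we do so in the worst case, and uniformly in $p$?}}
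\end{center}

\subsection{Our Contributions}

Bhattacharya, Costa, Garg, Lattanzi and Parotsidis~\cite{BCGLP24} initiated the joint study of these three measures, and gave a trade-off for every $p$. Later work concentrated on $p\in\{1,2,\infty\}$; see Table~\ref{tab}. For $k$-center the question was settled by Grilnberger and Skarlatos~\cite{GS26}. For $k$-median and $k$-means, to our knowledge, no constant approximation with constant recourse was known, even with amortization and unlimited running time. We answer the question affirmatively for all $p$.

\begin{table}[ht]
\centering\small
\begin{tabular}{cccccc}
\toprule
Objective & Approximation & Update Time & Recourse & Type of Bounds & Paper\\
\midrule
$p<\infty$ & $O(p/\epsilon)$ & $\tilde O(k^{1+\epsilon}p/\epsilon^3)$ & $\tilde O(k^\epsilon/\epsilon)$ & amortized & \cite{BCGLP24}\\
$p=1$ & $O(1)$ & $\tilde O(k)$ & $O(\log^2\Delta)$ & amortized & \cite{BCF25}\\
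$p=1,2$ & $O(1)$ & $\tilde O(k)$ & $O(\log^3\Delta)$ & worst-case & \cite{Fan26}\\
$p=\infty$ & $O(1)$ & $\tilde O(k)$ & $O(1)$ & worst-case & \cite{GS26}\\
$p\in[1,\infty]$ & $O(1)$ & $\tilde O(k)$ & $O(1)$ & worst-case & {\bf Theorem~\ref{thm:main}}\\
\bottomrule
\end{tabular}
\caption{Fully dynamic $(k,p)$-clustering in general metrics. The algorithm of~\cite{BCF25} also handles $p=2$, with polylogarithmic recourse. The result of~\cite{Fan26} is stated for unit weights.}
\label{tab}
\end{table}

\begin{theorem}\label{thm:main}
For every $p\in[1,\infty]$, there is a randomized fully dynamic algorithm for weighted $(k,p)$-clustering with $O(1)$ approximation ratio, $O(1)$ worst-case recourse and $\tilde O(k)$ worst-case update time. The hidden constants do not depend on $p$. The recourse and time bounds always hold. For any constant $c$, the approximation guarantee holds after any given update with probability at least $1-n^{-c}$, even if the adversary sees all past random choices.
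\end{theorem}

\begin{corollary}
Fully dynamic $k$-median and $k$-means admit $O(1)$ approximation algorithms with $O(1)$ worst-case recourse and $\tilde O(k)$ worst-case update time.
\end{corollary}

Randomization is necessary here, since no deterministic algorithm achieves a constant approximation for static $k$-median in $\tilde O(nk)$ time~\cite{CF25}. We use it only to compress the input to $O(k)$ points. The compressed input is given to the following algorithm.

\begin{theorem}\label{thm:det}
For every $p\in[1,\infty]$, there is a deterministic fully dynamic algorithm for $(k,p)$-clustering with $O(1)$ approximation ratio, $O(1)$ worst-case recourse and $\tilde O(n)$ worst-case update time, with constants independent of $p$. An update may change the weight of one point arbitrarily.
\end{theorem}

The recourse analysis uses very little about the $\ell^p$-norm. It therefore extends to objectives such as the sum of the $\ell$ largest distances, or ordered $k$-median.

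\begin{theorem}\label{thm:norm}
Let the points be unweighted, and let the objective be any monotone symmetric norm on $\mathbb R^n$, applied to the vector $(d(y,S))_{y\in V}$ padded with zeros. There is a deterministic fully dynamic algorithm, with no bound on its running time, whose approximation ratio and worst-case recourse are absolute constants.
\end{theorem}

Our constants are very large and we have not tried to reduce them. In particular, we do not know whether a single swap per update suffices for $k$-median, as it does for $k$-center~\cite{FS25}.

\medskip\noindent{\bf Related Work.}
Clustering with small recourse was first studied under insertions only~\cite{LV17,FLNS21}. Constant recourse for fully dynamic $k$-center is due to~\cite{LHGRJ24}, and was sharpened and made fast in~\cite{FS25,BCFLP25,GS26}. For $p=\infty$, Theorem~\ref{thm:main} recovers the bounds of~\cite{GS26} by a different method. In Euclidean space, update time $o(k)$ is possible with polylogarithmic recourse~\cite{BCFJJL25}.

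\subsection{Our Techniques}

We build on the framework of~\cite{FLNS21,BCF25}. Suppose that $r$ centers can be closed at a constant loss in cost. Then the next $\Theta(r)$ updates can be absorbed by opening a center at each updated point. Suppose also that many more than $r$ centers cannot be closed. Then any two good solutions nearly coincide on all but $O(r)$ centers. If our centers are \emph{robust}, meaning that they are well placed at every small scale, the nearly coinciding ones can be kept, and $O(r)$ changes give a fresh solution. The factors of $\log\Delta$ in~\cite{BCF25,Fan26} arise in restoring robustness afterwards. We add two ideas to this framework.

\medskip\noindent{\bf Centers That Lose Robustness Are Cheap to Close.}
Earlier analyses follow the effect of an update through all distance scales. We count the centers that need repair in one step. Only $O(r)$ centers are new, are close to an updated point, or have seen the distance to their nearest fellow center more than double. Any other center can fail to be robust only at a scale comparable to that distance. But then half of its cluster already pays a comparable distance, so the center is cheap to close. By the choice of $r$, only $O(r)$ centers are cheap to close (Claim~\ref{cl:flag}).

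\medskip\noindent{\bf A Two-Sided Slack.}
Deletions can make the optimum drop. To control this, \cite{BCF25,Fan26} show that if closing $r$ centers hurts little, then opening $\Omega(r)$ more centers helps little. This is false for $p=\infty$, as $k+1$ equidistant points show. We instead choose $r$ where the ratio $\Opt_{k-r}/\Opt_{k+r}$ crosses a large constant, and we keep a robust reference solution with $k+r$ centers. This is what makes our constants independent of $p$.

\medskip
The remaining ingredients adapt known ones. Rebuilding in the background, migrating gradually between solutions, and overlapping successive summaries of the input all appear in~\cite{Fan26}. Our static subroutines come from the greedy algorithm of~\cite{MP03}, as simplified in~\cite{DS24}, and from a reduction in~\cite{BCFJJL25}. Our sparsifier uses the successive sampling of~\cite{MP04}, made dynamic in~\cite{BCLP23,GS26}. We prove the versions we need, since we require weights and constants independent of $p$.

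\section{Preliminaries}\label{sec:prelim}

All points come from a ground metric space $(\VV,d)$. In the analysis we may take $\VV$ to be finite. Distances between distinct points, and the input weights in Theorem~\ref{thm:main}, lie in $[1,\Delta]$. The bounds $\Delta\ge2$ and $n\ge\max(k,2)$ are known. A distance query or an arithmetic operation, including a $p$-th power, takes unit time. From now on $p$ is finite. The case $p=\infty$ follows by using unit weights and $p=\lceil\log_2 n\rceil$, which changes the objective by a factor of at most $2$.

An \emph{instance} is a function $w:\VV\to\mathbb R_{\ge0}$, and $V$ denotes its support. We write
\[
\|f\|:=\Big(\sum_{y\in V}w(y)f(y)^p\Big)^{1/p},\qquad \cl_w(S):=\|d(\cdot,S)\|,\qquad \Ball(z,\rho):=\{y\in V: d(y,z)\le\rho\}.
\]
The empty set of centers has cost $0$ if $V=\emptyset$, and cost $\infty$ otherwise. Until Section~\ref{sec:proper} we allow \emph{improper} solutions, whose centers may lie anywhere in $\VV$. Accordingly, $\Opt_j(w)$ is the least cost of a set of at most $j$ points of $\VV$. This is at most the proper optimum. By convention, $\Opt_j(w):=\infty$ for $j\le0$. We omit $w$ when it is clear, and $\oplus$ denotes symmetric difference.

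The next two lemmas are standard; see~\cite{CKY06,BCGLP24}.

\begin{lemma}[Projection Lemma]\label{lem:proj}
If $x'$ is a point of $X$ nearest to $x$, then $d(y,x')\le d(y,X)+2d(y,x)$ for all $y\in\VV$.
\end{lemma}
\begin{proof}
We have $d(y,x')\le d(y,x)+d(x,X)$ and $d(x,X)\le d(x,y)+d(y,X)$.
\end{proof}

\begin{lemma}[Lazy Updates Lemma]\label{lem:lazy}
Let $w$ and $w'$ agree outside a set $U$ with $|U|\le u$. Then $\cl_{w'}(S\cup U)\le\cl_w(S)$ for every $S$. Hence $\Opt_{j+u}(w')\le\Opt_j(w)$ for every integer $j$.
\end{lemma}
\begin{proof}
The points of $U$ pay nothing, and no other point pays more than before.
\end{proof}

We will often charge the cost of some points to other points of at least the same weight.

\begin{observation}[Charging]\label{obs:charge}
Let $(P_i)$ and $(Q_i)$ be two families of subsets of $V$, each pairwise disjoint, with $w(P_i)\le w(Q_i)$ for all $i$. Let $f,g\ge0$, where $g$ vanishes outside $\bigcup_iP_i$. If there are numbers $a_i\ge 0$ such that $g\le a_i$ on $P_i$ and $f\ge a_i$ on $Q_i$, then $\|g\|\le\|f\|$.
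\end{observation}
\begin{proof}
$\|g\|^p\le\sum_iw(P_i)a_i^p\le\sum_iw(Q_i)a_i^p\le\|f\|^p$.
\end{proof}

\noindent{\bf Clusters and Territories.}
Let $B$ be a set of centers and $x\in B$. The \emph{cluster} $K_B(x)$ consists of the points of $V$ whose nearest center is $x$, with ties broken in a fixed way. The \emph{isolation} of $x$ is $\iso_B(x):=d(x,B\setminus\{x\})$, which is $\infty$ if $|B|=1$. The \emph{territory} of $x$ is $\{y\in\VV:d(y,x)<\iso_B(x)/2\}$. Territories are pairwise disjoint, and the points of $V$ in the territory of $x$ belong to $K_B(x)$.

\begin{observation}\label{obs:color}
If $|B|\ge2$, then $B$ has a $2$-coloring in which every $x$ is at distance exactly $\iso_B(x)$ from some center of the other color.
\end{observation}
\begin{proof}
Properly $2$-color a minimum spanning tree of $B$. This tree has an edge of length $\iso_B(x)$ at every $x$.
\end{proof}

\noindent{\bf Auxiliary Data Structures.}
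For each $z\in V$ we store $V$ in a balanced search tree ordered by distance from $z$, with subtree weights. This gives $w(\Ball(z,\rho))$ in $O(\log n)$ time. For the set $S$ of $O(k)$ centers currently being processed, and each $z\in V\cup S$, we also store $S$ ordered by distance from $z$. Changing one weight or one center takes $O(n\log n)$ time. So does computing all clusters, all isolations and the cost of $S$. We abbreviate $\TT:=n\log n\log\Delta$.

\subsection{Organization}
Section~\ref{sec:alg} proves Theorems~\ref{thm:det} and~\ref{thm:norm}, using two static subroutines that are implemented in Section~\ref{sec:sub}. Section~\ref{sec:sparse} compresses the input and proves Theorem~\ref{thm:main}.

\section{Our Algorithm for Dynamic $k$-Clustering (Theorem~\ref{thm:det})}\label{sec:alg}

\noindent{\bf Roadmap.}
Sections~\ref{sec:blocks} and~\ref{sec:robust} concern a fixed instance. Section~\ref{sec:rebuild} defines the state of the algorithm, which includes a slack $r$, and shows how to restore it with $O(r)$ changes after $\Theta(r)$ updates. Section~\ref{sec:worst} spreads this work over time. Section~\ref{sec:proper} makes the solution proper, and Section~\ref{sec:norm} treats general norms.

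\subsection{Basic Building Blocks}\label{sec:blocks}

We need one subroutine that opens centers and one that closes them. Both are deterministic.

\begin{lemma}\label{lem:extend}
Given a set $B$ of $O(k)$ centers and an integer $1\le m=O(k)$, the procedure $\Extend(B,m)$ adds at most $m$ centers to $B$ in $O(m\TT)$ time. The resulting set has cost at most $260\,\cl(B\cup T)$, for every $T\subseteq\VV$ with $|T|\le m$.
\end{lemma}

\begin{lemma}\label{lem:shrink}
Given a set $D$ of $O(k)$ centers and an integer $j\ge1$, let $q:=\max(0,|D|-j)$. The procedure $\Shrink(D,j)$ runs in $O((q+1)\TT)$ time and returns a set $D'$ with
\[
|D'|\le j,\qquad |D'\oplus D|\le7q,\qquad \cl(D')\le1300\,(\cl(D)+\Opt_j).
\]
\end{lemma}

The next lemma bounds the number of centers that are cheap to close. Given $f:V\to\mathbb R_{\ge0}$, call a center $x\in B$ \emph{$f$-loose} if the points $y\in K_B(x)$ with $f(y)\ge\iso_B(x)$ carry at least half of the weight of $K_B(x)$.

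\begin{lemma}[Removal Lemma]\label{lem:loose}
Let $r\ge1$ and $|B|\le k+r$. If $\Opt_{k-r}>\cl(B)+2\|f\|$, then fewer than $4r$ centers of $B$ are $f$-loose.
\end{lemma}
\begin{proof}
Otherwise there is a set $R$ of $2r$ loose centers with the same color in Observation~\ref{obs:color}. Each $x\in R$ is within $\iso_B(x)$ of $B\setminus R$. So closing $R$ increases the distance paid by $y\in K_B(x)$, $x\in R$, by at most $\iso_B(x)$, and affects no other point.

Let $Q_x:=\{y\in K_B(x):f(y)\ge\iso_B(x)\}$ and $P_x:=K_B(x)\setminus Q_x$. On the sets $Q_x$ the increase is at most $f$. On the sets $P_x$ it has norm at most $\|f\|$, by Observation~\ref{obs:charge}. Thus $B\setminus R$ is a nonempty set of at most $k-r$ centers with cost at most $\cl(B)+2\|f\|$, a contradiction.
\end{proof}

\subsection{Robust Centers}\label{sec:robust}

We use a variant of the robust centers of~\cite{FLNS21}. It depends only on the current instance, and not on how or when a center was created.

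\begin{definition}
Let $x\in\VV$, $z\in V$ and $\delta:=d(x,z)>0$. We say that $z$ \emph{beats} $x$ if
\[
w(\Ball(z,\delta/32))>\tfrac12\,w(\Ball(z,32\delta)).
\]
A set $B$ is \emph{robust} if no $x\in B$ is beaten by a point within distance $\iso_B(x)/400$ of $x$.
\end{definition}

If a robust set cannot be shrunk cheaply, then a few more centers make it competitive with any good solution. Crucially, the cost bound below does not involve $\cl(B)$, so errors will not accumulate over time.

\begin{lemma}[Augmentation Lemma]\label{lem:aug}
Let $r\ge1$, let $B$ be robust with $|B|\le k+r$, and let $|S^\star|\le k+3r$. If $\Opt_{k-r}>1601\,(\cl(B)+\cl(S^\star))$, then some $T\subseteq S^\star$ with $|T|\le16r$ satisfies $\cl(B\cup T)\le152\,\cl(S^\star)$.
\end{lemma}
\begin{proof}
Since $\cl(B)<\Opt_{k-r}$, we have $|B|\ge k-r$. Call $x\in B$ \emph{near} if some point of $S^\star$ is within $\iso_B(x)/800$ of it. By the triangle inequality, every other center is $f$-loose for $f:=800\,(d(\cdot,B)+d(\cdot,S^\star))$. By Lemma~\ref{lem:loose}, the number $N$ of near centers is therefore at least $k-5r$.

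Call a near center $x$ \emph{matched} if its territory contains exactly one point of $S^\star$, and denote this point by $\gamma_x$. The territory of any other near center contains at least two points of $S^\star$. So the number $M$ of matched centers satisfies $M+2(N-M)\le|S^\star|$. Let $T$ be $S^\star$ without the points $\gamma_x$. Then
\[
|T|=|S^\star|-M\le2(|S^\star|-N)\le16r.
\]

For a matched center $x$, let $\eta_x:=d(x,\gamma_x)\le\iso_B(x)/800$ and $P_x:=\{y\in V:d(y,\gamma_x)<\eta_x/100\}$. Consider a point $y\in V$ outside all the sets $P_x$. Its nearest point in $S^\star$ is either in $T$, or is some $\gamma_x$ with $\eta_x\le100\,d(y,\gamma_x)$. In both cases $d(y,B\cup T)\le101\,d(y,S^\star)$.

Now suppose that $P_x\ne\emptyset$. Pick $z\in P_x$ and let $\delta:=d(x,z)$. Then $0<0.99\eta_x\le\delta\le1.01\eta_x\le\iso_B(x)/400$, and $P_x\subseteq\Ball(z,\eta_x/50)\subseteq\Ball(z,\delta/32)$. Since $z$ does not beat $x$, the set
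\[
Q_x:=\Ball(z,32\delta)\setminus\Ball(z,\delta/32)
\]
has weight at least $w(P_x)$. Every $y\in Q_x$ is within $33\delta\le\iso_B(x)/12$ of $x$. So $y$ lies in the territory of $x$, and its nearest point in $S^\star$ is $\gamma_x$. Hence $d(y,S^\star)\ge\delta/32-\eta_x/100\ge\eta_x/50$. On the other hand, the points of $P_x$ are within $1.01\eta_x$ of $x$. By Observation~\ref{obs:charge}, the distances to $B$ on the sets $P_x$ have norm at most $51\,\cl(S^\star)$. Adding the two bounds proves the lemma.
\end{proof}

\noindent{\bf Repairing a Center.}
For $z\in V$ and $\delta:=d(x,z)>0$, say that $z$ \emph{attracts} $x$ if
\[
w(\Ball(z,\delta/16))>\tfrac12\,w(\Ball(z,16\delta)).
\]
This is a relaxed form of beating: if $z$ beats $c$, then $z$ attracts every $x$ with $d(z,c)/2\le d(z,x)\le2d(z,c)$.

The procedure $\Repair(x,L)$ starts with $x_0:=x$ and $L_0:=L$. If no point within distance $L_i$ of $x_i$ attracts $x_i$, it returns $x_i$. Otherwise it lets $x_{i+1}$ be a \emph{farthest} such point, sets $L_{i+1}:=\delta_i:=d(x_i,x_{i+1})$, and continues.

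\begin{lemma}\label{lem:repair}
$\Repair(x,L)$ runs in $O(\TT)$ time. Its output $c$ is not beaten by any point within distance $L/2$ of $c$. If the procedure moves at all, then $d(x,c)\le\frac{15}{14}\delta_0$.
\end{lemma}
\begin{proof}
We use the following fact twice.
\begin{quote}
$(\ast)$ Let $P\cup Q\subseteq P^+\cap Q^+$. If $w(P)>w(P^+)/2$ and $w(Q)>w(Q^+)/2$, then $P\cap Q\ne\emptyset$.
\end{quote}
Indeed, disjointness would give both $w(P)>w(Q)$ and $w(Q)>w(P)$. In both uses we take $P:=\Ball(x_{i+1},\delta_i/16)$ and $P^+:=\Ball(x_{i+1},16\delta_i)$.

First, we show that $\delta_{i+1}\le\delta_i/15$. Otherwise $\delta_i/15<\delta_{i+1}\le\delta_i$. Then the sets $Q:=\Ball(x_{i+2},\delta_{i+1}/16)$ and $Q^+:=\Ball(x_{i+2},16\delta_{i+1})$ satisfy the hypotheses of $(\ast)$. Yet $P\cap Q=\emptyset$, because $(\delta_i+\delta_{i+1})/16<\delta_{i+1}$. It follows that there are $O(\log\Delta)$ steps, each taking $O(n\log n)$ time, and that
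\[
d(x_i,c)\le\tfrac{15}{14}\delta_i,\qquad d(x_{i+1},c)\le\tfrac1{14}\delta_i.
\]

Next, suppose that $z$ beats $c$, with $\delta:=d(z,c)\le L/2$. Let $i$ be the largest index such that $i=0$ or $d(z,x_i)\le L_i$. If $i$ were the final index, then $z$ would attract $x_i=c$ from within distance $L_i$, and the procedure would not have stopped. So $x_{i+1}$ exists, and $d(z,x_{i+1})>\delta_i$.

If $\delta\ge3\delta_i$, then $\delta/2\le d(z,x_i)\le2\delta$, so $z$ attracts $x_i$. Moreover $\delta_i<d(z,x_i)\le L_i$, where for $i=0$ we use $2\delta\le L$. This contradicts the choice of $x_{i+1}$.

If $\delta<3\delta_i$, then $\delta_i<d(z,x_{i+1})\le\delta+\delta_i/14<4\delta_i$, and in particular $\delta>\frac{13}{14}\delta_i$. So $Q:=\Ball(z,\delta/32)$ and $Q^+:=\Ball(z,32\delta)$ satisfy the hypotheses of $(\ast)$. Yet $P\cap Q=\emptyset$, because $\delta_i/16+\delta/32<\delta_i$. This is again a contradiction.
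\end{proof}

Call a center $x\in C$ \emph{flagged} if it is beaten by a point within distance $\iso_C(x)/200$. The procedure $\Robustify(C)$ simultaneously replaces every flagged center $x$ by $\Repair(x,\iso_C(x)/100)$. One such round suffices.

\begin{lemma}\label{lem:robustify}
The set $C':=\Robustify(C)$ is robust, and $\cl(C')\le6\,\cl(C)$. If $b$ centers are flagged, then $|C'\oplus C|\le2b$ and the running time is $O((b+1)\TT)$.
\end{lemma}
\begin{proof}
A point can flag only its nearest center, so the flagged centers are found in $O(n\log n)$ time. The time bound follows from Lemma~\ref{lem:repair}, and the bound on $|C'\oplus C|$ is clear.

Let $x'$ be the new position of $x\in C$, so that $d(x,x')\le\iso_C(x)/50$. Every distance between two centers changes by at most $4\%$, and so $\iso_{C'}(x')\le2\,\iso_C(x)$. Whether or not $x$ was flagged, $x'$ is not beaten from within distance $\iso_C(x)/200$. Hence $C'$ is robust.

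Suppose that $x$ moves, and let its first step be to $z$, at distance $\delta$. Put $P_x:=\{y\in K_C(x):d(y,x)<\delta/2\}$ and $Q_x:=\Ball(z,\delta/16)$. Points of $K_C(x)\setminus P_x$ satisfy $d(y,x')\le4\,d(y,x)$. Since $P_x\subseteq\Ball(z,16\delta)\setminus Q_x$ and $z$ attracts $x$, we have $w(P_x)\le w(Q_x)$. Points of $P_x$ are within $\frac{11}{7}\delta$ of $x'$. Points of $Q_x$ lie in the territory of $x$, at distance at least $\frac{15}{16}\delta$ from $C$. By Observation~\ref{obs:charge}, the new distances on the sets $P_x$ have norm at most $2\,\cl(C)$. Thus $\cl(C')\le(4+2)\,\cl(C)$.
\end{proof}

\subsection{Rebuilding with Small Recourse}\label{sec:rebuild}

Fix $\alpha:=10^8$ and $A:=10^4\alpha$. For an integer $j\ge0$, we say that an instance is
\[
\text{\emph{steep at $j$} if }\ \Opt_{k-j}>A\cdot\Opt_{k+j},\qquad
\text{\emph{flat at $j$} if }\ \Opt_{k-j}\le\alpha^2A\cdot\Opt_{k+j}.
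\]
An instance may be both. Every instance is flat at $0$, and none is flat at any $j\ge k$.

\begin{definition}
A \emph{valid state} for an instance consists of an integer \emph{slack} $r\ge1$, a \emph{base} $B\subseteq\VV$ and a \emph{core} $X\subseteq\VV$ with the following properties.
\begin{enumerate}[label={\em (P\arabic*)}]
\item The instance is steep at $r$ and flat at $r-1$. In particular, $r\le k$.
\item $B$ is robust, $|B|\le k+r$, and $\cl(B)\le6\alpha\cdot\Opt_{k+r}$.
\item $|X|\le k-r+1$ and $\cl(X)\le\alpha^3A\cdot\Opt_{k+r-1}$.
\item $|X\oplus B|\le1300\,r$.
\end{enumerate}
\end{definition}

The state $(k,\emptyset,\emptyset)$ is valid for the empty instance. Now let $(r,B,X)$ be valid for $w$, and let $w'$ agree with $w$ outside a set $U$ of at most $u:=\lceil r/4\rceil$ points. The procedure $\Rebuild$ applies these changes to the data structures, and then performs the following steps on $w'$.

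\begin{enumerate}
\item Let $D:=\Extend(B,17r)$. Below, $D_j$ stands for $\Shrink(D,j)$, computed when needed.
\item Set $\mathit{lo}:=\max(0,r-1-u)$ and $\mathit{hi}:=r+u$. While $\mathit{hi}-\mathit{lo}>1$, let $j:=\lfloor(\mathit{lo}+\mathit{hi})/2\rfloor$ and do the following. If $j\ge k$ or $\cl(D_{k-j})>\alpha A\cdot\cl(D_{k+j})$, set $\mathit{hi}:=j$. Otherwise set $\mathit{lo}:=j$.
\item Return $r':=\mathit{hi}$, \ $B':=\Robustify(D_{k+r'})$ and $X':=D_{k-r'+1}$.
\end{enumerate}

\begin{lemma}\label{lem:rebuild}
The state $(r',B',X')$ is valid for $w'$. Moreover $r/2\le r'\le2r$ and $|X'\oplus X|=O(r)$, and $\Rebuild$ takes $O(r\TT\log n)$ time.
\end{lemma}

We prove the lemma through three claims.

\begin{claim}\label{cl:D}
If $\max(1,k-2r)\le j\le k+2r$, then $\Opt_j(w')\le\cl_{w'}(D_j)\le\alpha\cdot\Opt_j(w')$ and $|D_j\oplus D|\le140r$.
\end{claim}
\begin{proof}
Let $S^\star$ attain $\Opt_{k+3r}(w)$. By (P1) and (P2),
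\[
1601\,(\cl_w(B)+\cl_w(S^\star))\le1601(6\alpha+1)\,\Opt_{k+r}(w)\le A\cdot\Opt_{k+r}(w)<\Opt_{k-r}(w).
\]
Let $T$ be the set given by Lemma~\ref{lem:aug} for $w$. Then $|T\cup U|\le17r$. Lemma~\ref{lem:extend} and two uses of Lemma~\ref{lem:lazy} give
\[
\cl_{w'}(D)\le260\,\cl_{w}(B\cup T)\le260\cdot152\cdot\Opt_{k+3r}(w)\le39520\cdot\Opt_{k+2r}(w').
\]
Now apply Lemma~\ref{lem:shrink}, noting that $1300\cdot39521\le\alpha$ and $|D|-j\le(k+18r)-(k-2r)=20r$.
\end{proof}

\begin{claim}\label{cl:slack}
The instance $w'$ is steep at $r'$ and flat at $r'-1$, and $r/2\le r'\le2r$.
\end{claim}
\begin{proof}
We show that $w'$ is always steep at $\mathit{hi}$ and flat at $\mathit{lo}$. Initially, (P1) and Lemma~\ref{lem:lazy} give
\[
\Opt_{k-r-u}(w')\ge\Opt_{k-r}(w)>A\cdot\Opt_{k+r}(w)\ge A\cdot\Opt_{k+r+u}(w').
\]
Likewise, either $\mathit{lo}=0$, or $\mathit{lo}=r-1-u$ and
\[
\Opt_{k-\mathit{lo}}(w')\le\Opt_{k-r+1}(w)\le\alpha^2A\cdot\Opt_{k+r-1}(w)\le\alpha^2A\cdot\Opt_{k+\mathit{lo}}(w').
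\]
Every tested $j$ is at most $r+u\le2r$. If $j\ge k$, then $w'$ is steep at $j$ by convention. Otherwise Claim~\ref{cl:D} shows that $w'$ is steep at $j$ when the test succeeds, and flat at $j$ when it fails. At the end $\mathit{lo}=r'-1$, and $r/2\le\max(1,r-u)\le r'\le r+u\le2r$.
\end{proof}

The next claim is the reason that our recourse does not depend on $\Delta$. Write $C:=D_{k+r'}$. By Claim~\ref{cl:D}, $|C\oplus B|\le157r$.

\begin{claim}\label{cl:flag}
At most $166r$ centers of $C$ are flagged in the instance $w'$.
\end{claim}
\begin{proof}
We first set aside three kinds of centers $x\in C$.
\begin{enumerate}[label=(\alph*)]
\item Centers $x\notin B$. There are $|C\setminus B|$ of these.
\item Centers $x\in B$ whose territory with respect to $B$ meets $U$. There are at most $u\le r$ of these, as territories are disjoint.
\item Centers $x\in B$ with $\iso_C(x)>2\,\iso_B(x)$. Map such a center to a nearest other center in $B$, which must lie in $B\setminus C$. If distinct $x,x'$ had the same image, with $\iso_B(x')\le\iso_B(x)$, then $\iso_C(x)\le d(x,x')\le2\,\iso_B(x)$. So the map is injective, and there are at most $|B\setminus C|$ of these.
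\end{enumerate}
In total we have set aside at most $158r$ centers. Let $x$ be any other flagged center, and let $z$ beat $x$ in $w'$ from distance $\delta\le\iso_C(x)/200$.

Suppose that $\delta\le\iso_B(x)/400$. Then every point within $32\delta$ of $z$ lies in the territory of $x$ with respect to $B$, where $w$ and $w'$ agree. So $z$ also beats $x$ in $w$, contradicting (P2). Therefore
\[
\delta>\iso_B(x)/400\ge\iso_C(x)/800.
\]

We now work in $w'$. The set $\Ball(z,\delta/32)$ lies in $K_C(x)$, and its points are at distance at least $\delta/2$ from $x$. Since $z$ beats $x$, this set outweighs the rest of $\Ball(z,32\delta)$, which includes all points at distance less than $\delta/2$ from $x$. So at least half of the weight of $K_C(x)$ is at distance at least $\delta/2>\iso_C(x)/1600$ from $x$. That is, $x$ is $f$-loose in $C$ for $f:=1600\,d(\cdot,C)$. By Claims~\ref{cl:D} and~\ref{cl:slack},
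\[
\cl(C)+2\|f\|=3201\,\cl(C)\le A\cdot\Opt_{k+r'}<\Opt_{k-r'}.
\]
By Lemma~\ref{lem:loose}, there are fewer than $4r'\le8r$ such centers.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rebuild}]
Claim~\ref{cl:slack} gives (P1) and the bounds on $r'$. Claim~\ref{cl:D} and Lemma~\ref{lem:robustify} give (P2). Claim~\ref{cl:D} and flatness at $r'-1$ give (P3). For (P4), Claims~\ref{cl:D} and~\ref{cl:flag} give
\[
|X'\oplus B'|\le|X'\oplus D|+|D\oplus C|+|C\oplus B'|\le(140+140+332)\,r\le1300\,r'.
\]
Also $|X'\oplus X|\le|X'\oplus B|+|B\oplus X|\le1457r$. Finally, we call $\Extend$ and $\Robustify$ once each, and $\Shrink$ a total of $O(\log n)$ times. Each call takes $O(r\TT)$ time. All the sets involved are within $O(r)$ changes of $B$, so moving the data structures between them fits in the same bound.
\end{proof}

\subsection{Achieving Worst-Case Recourse and Update Time}\label{sec:worst}

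Let $U(a,b]$ be the set of points touched by updates $a+1,\dots,b$. Suppose that $(r,B,X)$ is valid for the instance $w$ obtained after update $t$; initially $t=0$. Let $u:=\lceil r/4\rceil$, $v:=\lceil r/8\rceil$ and $t':=t+u$, and let $w'$ be the instance after update $t'$. At update $t'$ we start a \emph{job} on the frozen instance $w'$. Later updates are logged, and do not affect the job. It has two stages.

\begin{enumerate}
\item Run $\Rebuild$ to obtain $(r',B',X')$. Let $\hat X:=X\cup U(t,t']$. For each $x\in X'$, find a nearest point $\pi(x)\in\hat X$.
\item Start with the list $Z:=(\pi(x))_{x\in X'}$. For each $x\in X'\setminus\hat X$ in turn, \emph{exchange} its entry $\pi(x)$ for $x$.
\end{enumerate}

By Lemma~\ref{lem:rebuild}, the job consists of $O(r\TT\log n)$ work and $O(r)$ exchanges. Count each exchange as $\TT\log n$ units of work. Performing $O(\TT\log n)$ units per update, with a large enough constant, we finish during updates $t',\dots,t'+v-1$ and make $O(1)$ exchanges per update. In particular, if $v=1$ then the whole job runs within update $t'$. The next job starts at update $t'+\lceil r'/4\rceil\ge t'+v$, so jobs do not overlap.

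After update $s$, the \emph{working set} is
\[
Y:=\begin{cases}X\cup U(t,s]&\text{if Stage 2 has not begun,}\\ Z\cup U(t',s]&\text{otherwise.}\end{cases}
\]
When the job ends we have $Z=X'$, and we adopt the new state. The second formula then becomes the first formula for that state.

\begin{lemma}\label{lem:Y}
After every update, $|Y|\le k$ and $\cl(Y)\le3\alpha^3A\cdot\Opt_k$ in the current instance. Each update adds $O(1)$ points to $Y$.
\end{lemma}
\begin{proof}
Let $w_s$ be the instance after update $s$, and let $(r,B,X)$ be the most recently adopted state. The next job has not finished, so $s-t\le u+v-2\le r-1$. By (P3) and Lemma~\ref{lem:lazy},
\[
\cl_w(X)\le\alpha^3A\cdot\Opt_{k+r-1}(w)\le\alpha^3A\cdot\Opt_k(w_s).
\]
In the first case, $|Y|\le|X|+r-1\le k$ and $\cl_{w_s}(Y)\le\cl_w(X)$.

In the second case, $s-t'\le v-1\le r'-1$. So $|Y|\le|X'|+r'-1\le k$, and as above $\cl_{w'}(X')\le\alpha^3A\cdot\Opt_k(w_s)$. For each $x\in X'$, the list $Z$ contains $x$ or $\pi(x)$. Lemmas~\ref{lem:proj} and~\ref{lem:lazy} therefore give
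\[
\cl_{w_s}(Y)\le\cl_{w'}(Z)\le\cl_{w'}(\hat X)+2\,\cl_{w'}(X')\le\cl_w(X)+2\,\cl_{w'}(X').
\]
Finally, starting Stage 2 adds no point to $Y$, since then $Z\subseteq\hat X$. The only additions are the updated point and one point per exchange.
\end{proof}

The set $Y$ may lose many points at once, so we remove centers lazily. We keep a set $S\supseteq Y$. After each update we add $Y\setminus S$ to $S$, and then remove points of $S\setminus Y$ only while $|S|>k$. There are no more removals than additions. Thus $S$ has $O(1)$ worst-case recourse, $|S|\le k$ and $\cl(S)\le\cl(Y)$.

\subsection{Maintaining a Proper Solution}\label{sec:proper}

The set $S$ may contain deleted points. We project it onto $V$ with the following tool.

\begin{lemma}[{\cite[Section 9.2 of the arXiv version]{BCGLP24}}]\label{lem:proper}
Let $S,V\subseteq\VV$ be sets of at most $n$ points that undergo insertions and deletions. One can deterministically maintain $\tilde S\subseteq V$ with $|\tilde S|\le|S|$ that contains a nearest point of $V$ for each $x\in S$ (if $V\neq\emptyset$). Each change to $S$ or $V$ takes $\tilde O(n)$ time and causes at most two changes to $\tilde S$.
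\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We output $\tilde S$. Lemma~\ref{lem:proj}, applied with $X=V$, gives $d(y,\tilde S)\le2d(y,S)$ for all $y\in V$. So the approximation ratio is at most $6\alpha^3A$, by Lemma~\ref{lem:Y}. Each update causes $O(1)$ changes to $S$ and $V$, and hence to $\tilde S$. The worst-case update time is $O(\TT\log n)+\tilde O(n)=\tilde O(n)$.
\end{proof}

\subsection{Extension to Symmetric Norms (Theorem~\ref{thm:norm})}\label{sec:norm}

Apart from Lemmas~\ref{lem:extend} and~\ref{lem:shrink}, the analysis above uses only three facts about $\|\cdot\|$: it is a norm, it is monotone, and it satisfies Observation~\ref{obs:charge}. With unit weights, that observation holds for every monotone symmetric norm. Indeed, injections $P_i\to Q_i$ combine and extend to a permutation of the coordinates under which $g$ is dominated by $f$.

It remains to supply the two subroutines, which we do by exhaustive search. Let $\Extend(B,m)$ add the best set of at most $m$ points of $V$. By Lemma~\ref{lem:proj}, its cost is at most $2\,\cl(B\cup T)$ whenever $|T|\le m$. Let $\Shrink(D,j)$ return the best subset of $D$ of size $\min(j,|D|)$. Projecting an optimal solution onto $D$ shows that its cost is at most $\cl(D)+2\,\Opt_j$. These procedures meet all guarantees of Lemmas~\ref{lem:extend} and~\ref{lem:shrink} except the running times. This proves Theorem~\ref{thm:norm}.

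\section{Implementing the Subroutines}\label{sec:sub}

\subsection{Opening Centers (Proof of Lemma~\ref{lem:extend})}

We run the greedy algorithm of~\cite{MP03,DS24} with the centers of $B$ already open. If $B=\emptyset$, we start with a dummy center at distance $\Delta$ from every point. It is useless once a real center is open, and we discard it at the end.

\medskip\noindent{\bf The Algorithm.}
The \emph{value} of the ball with center $x$ and radius $\rho$ is $\rho^p\,w(\Ball(x,\rho))$. For $y\in V$, let $\val_S(y)$ be the value of the ball with center $y$ and radius $d(y,S)/64$. This cannot increase as $S$ grows. Let $S_0:=B$. For $i=1,\dots,m$, stop if $\cl(S_{i-1})=0$, and otherwise do the following.
\begin{enumerate}
\item Choose $y_i\in V$ maximizing $\val_{S_{i-1}}(y_i)$. Let $R_i:=d(y_i,S_{i-1})>0$.
\item Let $x_0:=y_i$ and $\rho_t:=2^{-t}R_i/64$. For $t\ge0$, choose $x_{t+1}\in\Ball(x_t,4\rho_t)$ maximizing $w(\Ball(x_{t+1},\rho_{t+1}))$.
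\item Once $4\rho_t<1$, the sequence stays at one point $c_i$. Set $S_i:=S_{i-1}\cup\{c_i\}$.
\end{enumerate}
Each iteration takes $O(\TT)$ time. We call the infinite sequence of balls $(x_t,\rho_t)$ \emph{path $i$}. The \emph{double} of such a ball is the set of points of $\VV$ within $2\rho_t$ of $x_t$. Summing the step lengths gives $d(x_t,c_i)\le8\rho_t$ and $d(y_i,x_t)\le8\rho_0-8\rho_t$. So all doubles on path $i$ lie within $R_i/8$ of $y_i$, and in particular they avoid $B$.

\medskip\noindent{\bf Analysis.}
We may assume that all $m$ iterations take place. Let $\lambda:=\max_{y\in V}\val_{S_m}(y)$. The first ball of every path has value at least $\lambda$.

Call the ball $(x_t,\rho_t)$ of path $i$ \emph{crowded} if $d(y_j,x_t)\le4\rho_t$ for some $j>i$. In that case $0<R_j\le d(y_j,c_i)\le12\rho_t$, so only finitely many balls are crowded. The \emph{tail} of a path is the part after its last crowded ball, or the whole path if there is none.

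\begin{claim}\label{cl:tail}
The first ball of every tail has value at least $\lambda$. Balls from different tails have disjoint doubles.
\end{claim}
\begin{proof}
The first statement is clear if no ball is crowded. Otherwise let $(x_t,\rho_t)$ be the last crowded ball, crowded by $y_j$. Then $y_j$ was a candidate for $x_{t+1}$, and $R_j/64\le\rho_{t+1}$. So the value of $(x_{t+1},\rho_{t+1})$ is at least that of the first ball of path $j$, which is at least $\lambda$.

Next, let $(x_t,\rho_t)$ be in the tail of path $i$, let $j>i$, and put $e:=d(y_j,x_t)>4\rho_t$. Then $R_j\le e+8\rho_t<3e$. So all doubles on path $j$ lie within $3e/8$ of $y_j$, whereas the double of $(x_t,\rho_t)$ lies within $e/2$ of $x_t$.
\end{proof}

Fix $T\subseteq\VV$ with $|T|\le m$. Replace each of its points by a nearest point of $V$, obtaining $T^\star\subseteq V$. By Lemma~\ref{lem:proj}, $S^\star:=B\cup T^\star$ satisfies $\cl(S^\star)\le2\,\cl(B\cup T)$.

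\begin{claim}\label{cl:val}
$\sum_{\gamma\in T^\star}\val_{S_m}(\gamma)\le\cl(S^\star)^p$.
\end{claim}
\begin{proof}
Call a ball in a tail \emph{free} if its double avoids $T^\star$, and hence $S^\star$. The points of a free ball contribute at least its value to $\cl(S^\star)^p$. From each tail select the first free ball, if there is one. The selected balls are disjoint, so their values sum to at most $\cl(S^\star)^p$. There are three kinds of tails.
\begin{enumerate}[label=(\alph*)]
\item The first ball is free. Then the selected ball has value at least $\lambda$.
\item The selected ball $(x_{t+1},\rho_{t+1})$ is not the first. Then some $\gamma\in T^\star$ lies within $2\rho_t$ of $x_t$, and we assign one such $\gamma$ to this tail. It was a candidate for $x_{t+1}$, and $d(\gamma,S_m)/64\le10\rho_t/64\le\rho_{t+1}$. So the selected ball has value at least $\val_{S_m}(\gamma)$.
\item No ball is free. Then the limit $c_i$ of the path is in $T^\star$. We assign it to this tail, and note that $\val_{S_m}(c_i)=0$.
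\end{enumerate}
By Claim~\ref{cl:tail}, the assigned points are distinct. There are $m\ge|T^\star|$ tails, so the unassigned points of $T^\star$ are no more numerous than the tails of kind (a). Each of them has $\val_{S_m}(\gamma)\le\lambda$, and the claim follows.
\end{proof}

A point whose nearest center in $S^\star$ belongs to $B$ pays no more in $S_m$ than in $S^\star$. Consider a point $y$ whose nearest center is $\gamma\in T^\star$, and let $\sigma:=d(\gamma,S_m)/64$. Then $d(y,S_m)\le65\max(d(y,\gamma),\sigma)$. Summing over all points and using Claim~\ref{cl:val},
\[
\cl(S_m)^p\le65^p\Big(\cl(S^\star)^p+\sum_{\gamma\in T^\star}\val_{S_m}(\gamma)\Big)\le2\cdot65^p\,\cl(S^\star)^p.
\]
Hence $\cl(S_m)\le130\,\cl(S^\star)\le260\,\cl(B\cup T)$, which proves Lemma~\ref{lem:extend}.

\subsection{Closing Centers (Proof of Lemma~\ref{lem:shrink})}

If $q=0$ we return $D$, and if $|D|\le4q$ we return $\Extend(\emptyset,j)$. In both cases the lemma is immediate. Otherwise, as in~\cite{BCFJJL25}, we restrict attention to $O(q)$ candidates for closing. Write $\omega(x):=w(K_D(x))$, and let $F$ consist of the $4q$ centers of $D$ with the smallest values of $\omega(x)\,\iso_D(x)^p$. We return $\Extend(D\setminus F,3q)$. The bounds on size, symmetric difference and time are clear. By Lemma~\ref{lem:extend} with $T=F\setminus R$, the cost bound follows from the next claim.

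\begin{claim}
Some $R\subseteq F$ with $|R|=q$ satisfies $\cl(D\setminus R)\le5\,(\cl(D)+\Opt_j)$.
\end{claim}
\begin{proof}
Let $S^\star$ attain $\Opt_j$. Choose $P\subseteq D$ of size $j$ that contains a nearest center for each point of $S^\star$. Let $R^\star:=D\setminus P$, so that $|R^\star|=q$, and let $\pi(x)$ be a nearest point of $P$ to $x\in R^\star$. For $y\in K_D(x)$, Lemma~\ref{lem:proj} gives $d(x,P)\le d(x,y)+d(y,P)\le2d(y,D)+2d(y,S^\star)$. Hence
\[
\sum_{x\in R^\star}\omega(x)\,d(x,P)^p\le\Gamma^p,\qquad\text{where }\Gamma:=2\,\cl(D)+2\,\Opt_j.
\]
Let $R_1:=R^\star\cap F$. The set $F\setminus(R^\star\cup\pi(R^\star))$ has at least $2q$ elements. So it contains a set $R_2$ of $|R^\star\setminus F|$ centers with the same color in Observation~\ref{obs:color}, applied to $D$. Let $R:=R_1\cup R_2$. This set has size $q$ and avoids $\pi(R^\star)$.

For $x\in R_1$ we have $d(x,D\setminus R)\le d(x,P)$. For $x\in R_2$, take a center $x'\notin R_2$ at distance $\iso_D(x)$. Either $x'\notin R$, or $x'\in R_1$ and $d(x',\pi(x'))\le d(x',x)$, because $x\in P$. So $d(x,D\setminus R)\le2\,\iso_D(x)$. By the choice of $F$,
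\[
\sum_{x\in R_2}\omega(x)\,\iso_D(x)^p\le\sum_{x\in R^\star\setminus F}\omega(x)\,\iso_D(x)^p\le\sum_{x\in R^\star\setminus F}\omega(x)\,d(x,P)^p.
\]
Therefore $\sum_{x\in R}\omega(x)\,d(x,D\setminus R)^p\le(2\Gamma)^p$. Minkowski's inequality gives $\cl(D\setminus R)\le\cl(D)+2\Gamma$.
\end{proof}

\section{Dynamic Sparsification}\label{sec:sparse}

To reduce the update time to $\tilde O(k)$ while keeping constant recourse, we need a small instance that changes at only $O(1)$ points per update. For unit weights and $p\in\{1,2\}$, such an instance of size $\tilde O(k)$ is given in~\cite{Fan26}.

\begin{theorem}\label{thm:sparse}
There is a randomized algorithm with $\tilde O(k)$ worst-case update time that maintains an instance $\hat w$ supported on $O(k)$ points of $V$, and changes it at $O(1)$ points per update. After any given update, with probability at least $1-n^{-c}$, every nonempty $S\subseteq\VV$ satisfies
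\[
\cl_w(S)\le\cl_{\hat w}(S)+O(\Opt_k(w)),\qquad \cl_{\hat w}(S)\le3\,\cl_w(S)+O(\Opt_k(w)).
\]
This holds against an adversary that sees all past random choices, and with constants independent of $p$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the algorithm of Theorem~\ref{thm:det} on $\hat w$. It receives $O(1)$ updates per input update. So its output $S\subseteq V$ has $O(1)$ recourse and is maintained in $\tilde O(k)$ time, both in the worst case. The second inequality of Theorem~\ref{thm:sparse} gives $\Opt_k(\hat w)=O(\Opt_k(w))$. The first then gives $\cl_w(S)=O(\Opt_k(w))$.
\end{proof}

We now prove Theorem~\ref{thm:sparse}. Each insertion creates a new \emph{item}, which is \emph{alive} until it is deleted. Time $t$ is the moment after update $t$, and $w_t$ is the instance at that time.

\subsection{Partitioning the Items into Groups}

We split the items into $O(\log\Delta)$ classes, so that weights within a class differ by a factor of at most $2$. The following structure is kept for each class separately, with a common clock that counts all updates.

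\medskip\noindent{\bf Layers and Versions.}
Let $\ell_h:=2^hk$ and $n_h:=64\ell_h$, and let $H\ge1$ be minimal with $n_H\ge n$. For each layer $h\in\{0,\dots,H\}$ and each multiple $t$ of $\ell_h$, there is a \emph{version} $(h,t)$. It splits an \emph{input} $I$ of items into \emph{groups} and a \emph{residue} of at most $n_h/4$ items. Each group has a \emph{leader}. Versions with $t\le0$ are empty.

The input of $(H,t)$ is the set of all items of the class alive at time $t$. For $h<H$, the \emph{parent} of $(h,t)$ is the version $(h+1,t')$ with $\ell_{h+1}\le t-t'<2\ell_{h+1}$. The input of $(h,t)$ consists of the items of the class that are alive at time $t$, and that either lie in the parent's residue or were inserted after time $t'$. Its size is at most $n_{h+1}/4+2\ell_{h+1}\le n_h$.

In layer $0$, each input item forms its own group and leads it. In a layer $h\ge1$, if $|I|\le n_h/4$ then all of $I$ is the residue. Otherwise we draw $\Theta(k\log n)$ independent uniform samples from $I$. The $n_h/4$ items farthest from the sample form the residue. Each other item joins the group led by its nearest sampled item.

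\medskip\noindent{\bf Update Time.}
A version $(0,t)$ is computed at time $t$. For $h\ge1$, version $(h,t)$ takes $\tilde O(n_hk)$ work, which we spread over the $\ell_h$ updates after time $t$. So every parent is ready when it is needed. The input is obtained from the update log and the parent's residue; for $h=H$ we use the previous input of layer $H$ in place of the residue.

Each group stores the total weight of its alive members, and keeps them in a search tree ordered by distance to the leader. An item is placed in this tree only if it is still alive, and is removed when it is deleted. We maintain version $(h,t)$ until time $t+8\ell_h$. Thus each layer has $O(1)$ versions at any time, and the total worst-case update time is $\tilde O(k)$.

\medskip\noindent{\bf The Cost of the Groups.}
Fix a multiple $t_0$ of $k$. Let $(0,t_0),(1,t_1),\dots,(H,t_H)$ be the \emph{chain} obtained by following parents. Then $t_0-t_h<4\ell_h=n_h/16$.

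Every item $y$ alive at time $t_0$ lies in exactly one group of the chain of its class. Indeed, it enters the input of the highest version $(h,t_h)$ for which it was inserted by time $t_h$, and is passed down through residues until it joins a group. Let $g(y)$ be the leader of this group. Over all classes, the chains have $\tilde O(k)$ groups.

\begin{lemma}\label{lem:groups}
With probability at least $1-n^{-c}/3$, the function $y\mapsto d(y,g(y))$ has norm at most $128\cdot\Opt_{5k}$ in the instance $w_{t_0}$.
\end{lemma}
\begin{proof}
Call the sample of a version in layer $h$ \emph{good} if, for every $y\in I$, it contains one of the $\lceil n_h/(40k)\rceil$ items of $I$ nearest to $y$, with ties broken in a fixed way. The sample is drawn after $I$ is determined, and each draw succeeds for a given $y$ with probability at least $1/(40k)$. The times $t_h$ do not depend on the adversary, and each layer of the chains has at most $n$ input items over all classes. So with a large enough constant in the sample size, all samples in these chains are good with probability at least $1-n^{-c}/3$. Assume this event.

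Let $S^\star$ attain $\Opt_{5k}(w_{t_0})$, and fix a class. Let $\nu_h$ be the largest distance from an item to its leader in version $(h,t_h)$, or $0$ if there are no groups. Suppose that $\nu_h>0$. The $n_h/4$ residue items are at distance at least $\nu_h$ from the sample. For each $\gamma\in S^\star$, fewer than $n_h/(40k)$ of them are at distance less than $\nu_h/2$ from $\gamma$. Otherwise one of these items would have $\lceil n_h/(40k)\rceil$ items at distance less than $\nu_h$, and by goodness it would be at distance less than $\nu_h$ from the sample. So at least $n_h/8$ residue items are at distance at least $\nu_h/2$ from $S^\star$. At least $n_h/16$ of them are still alive at time $t_0$.

Let $a_1\ge a_2\ge\cdots$ be the distances to $S^\star$ of the items of the class alive at time $t_0$. We have shown that $a_i\ge\nu_h/2$ for $n_h/32<i\le n_h/16$ whenever $\nu_h>0$. These ranges are disjoint for different $h$. Summing over the same items, we get
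\[
\sum_y d(y,g(y))^p\le\sum_hn_h\nu_h^p\le32\cdot2^p\sum_ia_i^p.
\]
Including the weights loses a factor of $2$. The lemma follows by summing over the classes, since $(64\cdot2^p)^{1/p}\le128$.
\end{proof}

\subsection{Maintaining the Sparsified Instance}

\noindent{\bf Summaries.}
\emph{Phase $i$} consists of updates $ik+1,\dots,(i+1)k$. At time $t_0=ik$ we read the groups of the chains and place the weight of each group on its leader. This gives an instance on $\tilde O(k)$ points. During phase $i$ we build the data structures for this instance and compute $C:=\Extend(\emptyset,5k)$ on it. This takes $\tilde O(k^2)$ work in total, or $\tilde O(k)$ per update.

Groups whose leaders have the same nearest point in $C$ form a \emph{bundle}. For an item $y$ in a bundle, let $\phi(y):=d(y,g(y))+d(g(y),C)$. In the event of Lemma~\ref{lem:groups}, the instance on the leaders has a solution with $5k$ centers and cost at most $129\cdot\Opt_{5k}(w_{t_0})$. By Lemma~\ref{lem:extend}, the norm of $\phi$ in $w_{t_0}$ is then $O(\Opt_{5k}(w_{t_0}))$.

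At a time $t$ in phases $i+1$ to $i+3$, \emph{summary $i$} consists of the following weighted \emph{tokens}.
\begin{itemize}
\item Each bundle with an alive member has a token. It carries the total alive weight of the bundle, and sits at an alive member minimizing $\phi$, with ties broken in a fixed way.
\item Each alive item inserted after time $t_0$ has a token with its own position and weight.
\end{itemize}
There are at most $9k$ tokens, and they all sit at points of $V$. An update creates, destroys or alters only one token. All tokens can be computed from the groups and the update log in $\tilde O(k)$ time.

Two items $y,y'$ in the same bundle satisfy $d(y,y')\le\phi(y)+\phi(y')$. So every alive item $y$ in a bundle is within $2\phi(y)$ of its token. By Minkowski's inequality, the costs of any nonempty set $S$ on $w_t$ and on summary $i$ differ by at most
\begin{equation}\label{eq:summary}
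O(\Opt_{5k}(w_{t_0}))\le O(\Opt_k(w_t)),
\end{equation}
where we used Lemma~\ref{lem:lazy} and $t-t_0\le4k$.

\medskip\noindent{\bf Switching Between Summaries.}
Each token is either \emph{on} or \emph{off}. The weight $\hat w(y)$ is the total weight of the tokens at $y$ that are on. Summary $i$ follows this schedule.
\begin{itemize}
\item In phase $i+1$, new tokens are on, and each update turns on up to nine older tokens.
\item In phase $i+2$, all tokens are on.
\item In phase $i+3$, new tokens are off, and each update turns off up to nine older tokens. The summary is then discarded.
\end{itemize}
Summaries with $i\le0$ have no bundles, so the schedule is also well defined in the first phases.

At any time, three summaries contribute to $\hat w$, and one of them is entirely on. So $\hat w$ is supported on at most $27k$ points of $V$ and changes at $O(1)$ points per update. With probability at least $1-n^{-c}$, the bound~\eqref{eq:summary} holds for all three summaries. The cost $\cl_{\hat w}(S)$ is at least the cost of $S$ on the summary that is entirely on. It is at most the sum of the costs of $S$ on the three summaries. These two facts give the two inequalities of Theorem~\ref{thm:sparse}, and complete its proof.

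\begin{thebibliography}{BCFJJL25}

\bibitem[BCF25]{BCF25}
S.~Bhattacharya, M.~Costa and E.~Farokhnejad.
Fully dynamic $k$-median with near-optimal update time and recourse.
In \emph{STOC}, 2025. arXiv:2411.03121.

\bibitem[BCFJJL25]{BCFJJL25}
S.~Bhattacharya, M.~Costa, E.~Farokhnejad, S.~H.-C. Jiang, Y.~Jin and J.~Lou.
Fully dynamic Euclidean $k$-means.
arXiv:2507.11256, 2025.

\bibitem[BCFLP25]{BCFLP25}
S.~Bhattacharya, M.~Costa, E.~Farokhnejad, S.~Lattanzi and N.~Parotsidis.
Almost optimal fully dynamic $k$-center clustering with recourse.
In \emph{ICML}, 2025. arXiv:2410.11470.

\bibitem[BCGLP24]{BCGLP24}
S.~Bhattacharya, M.~Costa, N.~Garg, S.~Lattanzi and N.~Parotsidis.
Fully dynamic $k$-clustering with fast update time and small recourse.
In \emph{FOCS}, 2024. arXiv:2408.01325.

\bibitem[BCLP23]{BCLP23}
S.~Bhattacharya, M.~Costa, S.~Lattanzi and N.~Parotsidis.
Fully dynamic $k$-clustering in $\tilde O(k)$ update time.
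In \emph{NeurIPS}, 2023. arXiv:2310.17420.

\bibitem[CF25]{CF25}
M.~Costa and E.~Farokhnejad.
Deterministic $k$-median clustering in near-optimal time.
arXiv:2504.15115, 2025.

\bibitem[CKY06]{CKY06}
M.~Chrobak, C.~Kenyon and N.~E. Young.
The reverse greedy algorithm for the metric $k$-median problem.
\emph{Information Processing Letters}, 97(2), 2006.

\bibitem[DS24]{DS24}
M.~Dupr\'e la Tour and D.~Saulpic.
Faster and simpler greedy algorithm for $k$-median and $k$-means.
arXiv:2407.11217, 2024.

\bibitem[Fan26]{Fan26}
C.~Fan.
Dynamic $k$-median with worst-case update time and recourse.
arXiv:2611.17296, 2026.

\bibitem[FLNS21]{FLNS21}
H.~Fichtenberger, S.~Lattanzi, A.~Norouzi-Fard and O.~Svensson.
Consistent $k$-clustering for general metrics.
In \emph{SODA}, 2021.

\bibitem[FS25]{FS25}
S.~Forster and A.~Skarlatos.
Dynamic consistent $k$-center clustering with optimal recourse.
In \emph{SODA}, 2025. arXiv:2412.03238.

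\bibitem[GS26]{GS26}
M.~Grilnberger and A.~Skarlatos.
Adaptive fully dynamic $k$-center clustering with (near-)optimal worst-case guarantees.
arXiv:2604.01726, 2026.

\bibitem[LHGRJ24]{LHGRJ24}
J.~{\L}\k{a}cki, B.~Haeupler, C.~Grunau, V.~Rozho\v{n} and R.~Jayaram.
Fully dynamic consistent $k$-center clustering.
In \emph{SODA}, 2024. arXiv:2307.13747.

\bibitem[LV17]{LV17}
S.~Lattanzi and S.~Vassilvitskii.
Consistent $k$-clustering.
In \emph{ICML}, 2017.

\bibitem[MP03]{MP03}
R.~R. Mettu and C.~G. Plaxton.
The online median problem.
\emph{SIAM Journal on Computing}, 32(3), 2003.

\bibitem[MP04]{MP04}
R.~R. Mettu and C.~G. Plaxton.
Optimal time bounds for approximate clustering.
\emph{Machine Learning}, 56, 2004.

\end{thebibliography}
\end{document}
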